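\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\smax}{smax}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\| #1\|_\circ}

\title{Higher-Order Methods for Faster Semidefinite Programming\\ and Quantum Zero-Sum Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an $\eps$-equilibrium of a zero-sum game between two quantum players in $\tilde O(\eps^{-2/3})$ iterations, each solving polylogarithmically many linear systems. The best previous worst-case rate with polylogarithmic dependence on the dimension was $\tilde O(\eps^{-1})$, and we prove that no deterministic first-order method improves on it. When one player is classical, which is the usual game formulation of a semidefinite program, we attain $\tilde O(\eps^{-2/3})$ with first-order queries alone. This matches a known lower bound. The deterministic first-order complexity of both problems is thus settled up to logarithmic factors, and the two answers differ.

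Our starting point is the idea of Bullins and Peng that the higher-order smoothness of softmax can be traded for a rate sublinear in $\eps^{-1}$. The matrix softmax lacks the Hessian stability on which later improvements of their rate depend. We show that control of its third-order terms is enough.
\end{abstract}

\section{Introduction}
Smoothing the largest eigenvalue is a standard way to solve a semidefinite program (SDP) approximately. It gives accuracy $\eps$ in $\tilde O(1/\eps)$ iterations \cite{Nem04,Nes07}, and the same rate holds for quantum zero-sum games \cite{V25}. For $\ell_\infty$ regression and classical matrix games this rate has been beaten \cite{BP,Ball,KOS26}. For their matrix counterparts, to our knowledge, every faster method pays a polynomial in the dimension or a constant that depends on the instance. We ask whether that is necessary.

Let $\cS_d$ be the set of \emph{states}, that is, positive semidefinite $d\times d$ matrices of trace one. We consider the game
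\begin{equation}\label{eq:game}
\min_{X\in\cS_m}\max_{Y\in\cS_d}\ \ip{Y,\cA X},
\end{equation}
where $\cA$ is a linear map between Hermitian matrices whose norm, from the trace norm to the operator norm, is at most one. A pair $(X,Y)$ is an \emph{$\eps$-equilibrium} if
\[
\gap(X,Y):=\lambda_{\max}(\cA X)-\lambda_{\min}(\cA^*Y)\le\eps .
\]
A \emph{first-order query} at $(X,Y)$ returns the two matrices $\cA X$ and $\cA^*Y$. Two cases are of particular interest.
\begin{itemize}
\item In a \emph{quantum zero-sum game} \cite{JW}, $\ip{Y,\cA X}=\tr U(X\otimes Y)$ for an observable $U$ with $\|U\|\le1$.
\item In an \emph{SDP game}, $\cA X=\sum_iX_{ii}A_i$ with $\|A_i\|\le1$. Its value is $\max_{Y\in\cS_d}\min_i\ip{A_i,Y}$, so this is the feasibility problem for an SDP of bounded trace with $m$ constraints \cite{AK}.
\end{itemize}

Bullins and Peng \cite{BP} observed that the higher derivatives of softmax are bounded. A Taylor model of the smoothed objective can therefore be trusted over long steps, and an accelerated scheme built on such steps needs fewer than $1/\eps$ linear system solves. We carry this idea over to the matrix softmax $\log\tr e^S$, with the following result.

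\begin{theorem}\label{thm:newton}
There is a deterministic method that finds an $\eps$-equilibrium of \eqref{eq:game} in $O(\eps^{-2/3}\log(md))$ iterations. Each iteration solves $O(\log^3(1/\eps))$ positive definite linear systems in $d^2$ unknowns, formed from $\cA$ and the first two derivatives of the matrix softmax.
\end{theorem}

This gives parallel depth $\tilde O(\eps^{-2/3})$ with polynomial work, for SDP games and quantum games alike. For SDP games we need not even be given the second-order part of the model, since it can be learned along the way.

\begin{theorem}\label{thm:sdp}
There is a deterministic method that finds an $\eps$-equilibrium of any SDP game with
\[
O\Big(\eps^{-2/3}\log^{4/3}(md)\,\log^2\frac{\log(md)}{\eps}\Big)
\]
first-order queries. This is optimal among deterministic methods, up to polylogarithmic factors.
\end{theorem}

The optimality claim follows from the lower bound of Kornowski and Shamir \cite{KS} for diagonal instances. For quantum games the answer is different, and the extra information used in Theorem~\ref{thm:newton} cannot be dispensed with.

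\begin{theorem}\label{thm:lower}
Let $k\ge1$ and $\eps<1/(6k)$. Every deterministic method that finds an $\eps$-equilibrium of all quantum zero-sum games with $m=d=2k+1$ makes at least $k$ first-order queries on some such game.
\end{theorem}

\subsection{Related work}
\paragraph{Higher-order accelerated methods:} Building on the framework of Monteiro and Svaiter \cite{MS}, Bullins and Peng \cite{BP} obtained the rate $\eps^{-4/5}$ for $\ell_\infty$ regression. Carmon et al.\ \cite{Ball} improved the exponent to $2/3$, using the fact that the Hessian of the vector softmax changes by only a constant factor within a small ball. This fails for matrices (Remark~\ref{rem:unstable}). Our outer loop in Section~\ref{sec:acc} borrows entropic trust regions from \cite{Game} and the damping of a rejected step size from \cite{Adapt}.

\paragraph{Matrix games:} The closest earlier work is that of Karmarkar, O'Carroll and Sidford \cite{KOS25,KOS26}, who solve classical zero-sum games with $\tilde O(\eps^{-2/3})$ matrix--vector products. This matches the deterministic lower bound of \cite{KS}; see \cite{WF} for randomized methods. Theorem~\ref{thm:sdp} takes two ideas from them: a model of the payoff that is corrected whenever it misleads, and regularization toward several earlier points at dyadic time scales. Learned models also appear in \cite{JJM}. The analysis in \cite{KOS26} rests on entrywise multiplicative stability of the iterates, which we replace by an operator inequality (Lemma~\ref{lem:env}). That paper leaves improvements in parallel depth open, and Theorem~\ref{thm:newton} gives one.

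\paragraph{Quantum zero-sum games:} Jain and Watrous \cite{JW} gave a parallel method with $\tilde O(\eps^{-2})$ iterations, and Vasconcelos et al.\ \cite{V25} reduced this to $\tilde O(\eps^{-1})$. Su, Vlatakis-Gkaragkounis and Xiong obtain faster rates with instance-dependent constants \cite{SVX25}, and an $\Omega(1/\eps)$ lower bound for the averaged output of optimistic matrix mirror-prox \cite{SVX26}. Theorem~\ref{thm:lower} covers every deterministic first-order method. It embeds a classical hard instance for linear equations \cite{Nem92,OX} in the off-diagonal entries of the two states.

\paragraph{Interior-point methods:} These solve an SDP game with $\tilde O(\sqrt{m+d})$ linear systems \cite{NN}, and remain preferable for very small $\eps$. Theorem~\ref{thm:newton} uses fewer systems once $\eps\gg(m+d)^{-3/4}$.

\subsection{Our contributions}
\begin{enumerate}
\item We break the $1/\eps$ barrier, in linear system solves and in parallel depth, for all games of the form \eqref{eq:game}.
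\item We determine the deterministic first-order complexity up to logarithmic factors: it is $\eps^{-2/3}$ for SDP games and $\eps^{-1}$ for quantum games.
\end{enumerate}
We do not claim a smaller sequential running time for explicitly given instances. Theorem~\ref{thm:newton} counts linear systems, and we have no matching lower bound for it. Theorem~\ref{thm:sdp} counts only queries.

\section{Setup}
We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_F$ for the operator, trace and Frobenius norms, and $\ip{A,B}=\tr AB$ for Hermitian $A,B$. The relative entropy of two states is $\KL(X\|X')=\tr X(\log X-\log X')$. We assume $m,d\ge2$ and $\eps\le1/2$, and put $\Gamma=\log(md)>1$. The notation $\tilde O$ hides factors polylogarithmic in $md/\eps$.

The two players are handled together as a pair $Z=(X,Y)$, which we regard as a block-diagonal matrix. Thus inner products, squared Frobenius norms and $\KL$ add over the two blocks. Define
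\[
F(Z)=(\cA^*Y,\,-\cA X).
\]
This map is linear and satisfies $\ip{Z,F(Z)}=0$.

Finally, states contain a copy of the Euclidean ball. For a Hermitian $X$ indexed by $\{0,\dots,n\}$, let $u(X)=(2X_{j0})_{j=1}^n\in\mathbb C^n$. Pairing $X$ with $|w\rangle\langle0|+|0\rangle\langle w|$ for unit $w\perp|0\rangle$ shows that $\|u(X)\|_2\le\|X\|_1$. Conversely, every $u$ with $\|u\|_2\le1$ equals $u(X)$ for the state
\[
X=\frac12\begin{pmatrix}1&u^\dagger\\u&uu^\dagger+(1-\|u\|_2^2)I/n\end{pmatrix}.
\]

\section{Matrix softmax approximation}
For Hermitian $S$ let $\smax(S)=\log\tr e^S$, so that $\smax(S)\ge\lambda_{\max}(S)$. The smoothing parameter is absorbed into the scale of $S$. For a pair $S=(S_1,S_2)$ put $\Phi(S)=\smax(S_1)+\smax(S_2)$, and note that $\Phi(0)=\Gamma$. Both of our methods work by keeping $\Phi$ small, for the following reason.

\begin{fact}\label{fact:gap}
Let $\sigma(S)=\lambda_{\max}(S_1)+\lambda_{\max}(S_2)$. Then $\sigma$ is sublinear and $\sigma\le\Phi$. If $\bar Z$ is the average of pairs of states $Z_t$ with weights $a_t>0$, then
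\[
0\le\Big(\sum_ta_t\Big)\gap(\bar Z)=\sigma\Big(-\sum_ta_tF(Z_t)\Big).
\]
\end{fact}

\subsection{Softmax calculus}
Let $\rho=\nabla\smax(S)=e^S/\tr e^S$. Duhamel's formula and H\"older's inequality give
\begin{equation}\label{eq:hess}
0\le\nabla^2\smax(S)[E,E]=\int_0^1\tr(\rho^sE\rho^{1-s}E)\,ds-\ip{\rho,E}^2\le\|E\|^2 .
\end{equation}
Hence $\smax$ is $1$-Lipschitz in the operator norm, and its gradient is $1$-Lipschitz from the operator norm to the trace norm. Substituting the formula for $\rho$, we obtain the first-order remainder
\begin{equation}\label{eq:breg}
R(S',S):=\smax(S')-\smax(S)-\ip{\rho,S'-S}=\KL(\rho\,\|\,\nabla\smax(S')).
\end{equation}
The Gibbs variational principle states that
\begin{equation}\label{eq:gibbs}
\min_X\ \ip{G,X}+\KL(X\|\rho)=\smax(S)-\smax(S-G),
\end{equation}
where the minimum is over states and is attained at $\nabla\smax(S-G)$. By Pinsker's inequality, $\KL(\cdot\|\rho)$ is $1$-strongly convex in the trace norm. We also use two standard estimates, whose short proofs are in the appendix.

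\begin{fact}\label{fact:est}
For states $X,X'$ we have $\|\sqrt X-\sqrt{X'}\|_F^2\le\KL(X\|X')$. If $\|E\|\le1$, then $R(S+E,S)\le\|E\sqrt\rho\|_F^2$.
\end{fact}
The identity \eqref{eq:breg} and Fact~\ref{fact:est} extend to pairs, with $\Phi$ in place of $\smax$, by adding over the blocks.

\subsection{Higher-order smoothness}
Along any line, the third derivative of the matrix softmax is controlled by its second derivative.

\begin{lemma}\label{lem:third}
For all Hermitian $S$ and $E$,
\[
|\nabla^3\smax(S)[E,E,E]|\le3\|E\|\,\nabla^2\smax(S)[E,E].
\]
Consequently, with $q=\frac12\nabla^2\smax(S)[E,E]$, we have $|R(S+E,S)-q|\le q/6$ whenever $\|E\|\le1/20$.
\end{lemma}
A bound of this kind also follows from Stahl's theorem \cite{Stahl}, and one is used in \cite{LC}. We give a direct proof in the appendix.

\begin{remark}\label{rem:unstable}
The lemma does not compare Hessians at nearby points. For $S=\diag(0,-g)$ and $E=\diag(0,1)$, the quantity \eqref{eq:hess} is at most $e^{-g}$. After $1$ is added to both off-diagonal entries of $S$, it is of order $g^{-3}$. Accordingly, we only ever compare a function with its model at the current point.
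\end{remark}

\section{Higher-order acceleration}\label{sec:acc}
We first turn Lemma~\ref{lem:third} into a solver for regularized softmax problems. Let $\mathcal X$ be a closed convex set in a finite-dimensional space with norm $\nm\cdot$. Let
\[
\varphi(x)=\smax(S+Mx)+\ip{\ell,x},\qquad\text{where }\|Mx\|\le\nm x\text{ and }|\ip{\ell,x}|\le\nm x .
\]
Let $\psi$ be continuous and $1$-strongly convex on $\mathcal X$, with minimum $0$ at $x_0$. Write $x_\lambda$ for the minimizer of $\varphi+\lambda\psi$. The model at $x$ is
\[
\Omega_{x,\lambda}(y)=\varphi(x)+\ip{\nabla\varphi(x),y-x}+q_x(y)+\lambda\psi(y),\qquad q_x(y)=\tfrac12\nabla^2\varphi(x)[y-x,y-x].
\]
A \emph{$\xi$-accurate Newton step} with weight $\lambda$ moves from $x$ to any point at which $\Omega_{x,\lambda}$ is within $\lambda\xi$ of its minimum over $\mathcal X$.

\begin{lemma}\label{lem:newton}
Given $\lambda>0$ and $\delta\in(0,1)$, there is an explicit sequence of $O(\log(2/\delta)+\log(2+1/\lambda))$ weights in $[\lambda,\max\{\lambda,120\}]$ with the following property. If $\psi(x_\lambda)\le1$, then $10^{-6}\delta^2$-accurate Newton steps with these weights, started at $x_0$, end within distance $\delta$ of $x_\lambda$. Moreover, at each step, from $x$ with weight $\lambda'$, the exact minimizer $y$ of the model satisfies $q_x(y)\le\lambda'$.
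\end{lemma}

Now set $\eta=\eps^{-1/3}$, fix a pair $S$, and let $X_0=\nabla\smax(S_1)$. For $a\in[0,\eta]$ define
\begin{equation}\label{eq:prox}
X_a=\arg\min_{X\in\cS_m}\ \frac a\eta\smax(S_2+\eta\cA X)+\KL(X\|X_0),\qquad h(a)=\KL(X_a\|X_0).
\end{equation}
We apply Lemma~\ref{lem:newton} twice. The first use handles the softmax in \eqref{eq:prox}. The second handles each resulting model, whose dual is again a softmax problem, now with a Euclidean regularizer.

\begin{lemma}\label{lem:solve}
For $a\in[1/(8\eta^3),\eta]$, there is a procedure $\mathsf{Solve}(S,a)$ that uses $O(\log^2(2\eta))$ linear systems and returns a state $X$. If $h(a)\le\eta^{-2}$, then $\|X-X_a\|_1\le1/(64\eta^8)$.
\end{lemma}

It remains to choose $a$. For a state $X$ we define the response, the residual and the change in potential:
\begin{align*}
Y(X)&=\nabla\smax(S_2+\eta\cA X),\\
r_a(X)&=\|X-\nabla\smax(S_1-a\cA^*Y(X))\|_1,\\
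\Xi_a(X)&=\Phi\big(S-aF(X,Y(X))\big)-\Phi(S).
\end{align*}

\begin{lemma}\label{lem:step}
For $a,b\in[0,\eta]$ the following hold.
\begin{enumerate}
\item[(i)] $h(0)=0$ and $|h(a)-h(b)|\le\eta|a-b|$.
\item[(ii)] If $\|X-X_a\|_1\le1/(64\eta^8)$, then $r_a(X)\le1/(32\eta^6)$.
\item[(iii)] If $r_a(X)\le1/(16\eta^6)$, then $\Xi_a(X)\le-h(a)+1/(4\eta^2)$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[h]
\caption{$\mathsf{FastGame}$}\label{alg:fast}
\begin{algorithmic}
\STATE $S=0$.
\FOR{$t=1,2,\dots$, until $\sum_sa_s\ge2\Gamma/\eps$}
\STATE $\mathit{lo}=0$, \ $\mathit{hi}=\eta$, \ $a=\eta$.
\LOOP
\STATE $X=\mathsf{Solve}(S,a)$.
\STATE \textbf{if} $r_a(X)>1/(16\eta^6)$ \textbf{then} $\mathit{hi}=a$
\STATE \textbf{else if} $a=\eta$ or $\Xi_a(X)\le-1/(2\eta^2)$ \textbf{then} exit the loop
\STATE \textbf{else} $\mathit{lo}=a$.
\STATE $a=(\mathit{lo}+\mathit{hi})/2$.
\ENDLOOP
\STATE $a_t=a$, \ $Z_t=(X,Y(X))$, \ $S\leftarrow S-a_tF(Z_t)$.
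\ENDFOR
\RETURN $\bar Z=\sum_ta_tZ_t/\sum_ta_t$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:newton}]
Consider the inner loop of Algorithm~\ref{alg:fast}. Whenever it sets $\mathit{hi}=a$, Lemmas~\ref{lem:solve} and~\ref{lem:step}(ii) show that $h(a)>\eta^{-2}$. Whenever it sets $\mathit{lo}=a$, part (iii) shows that $h(a)<\frac34\eta^{-2}$. So if the first pass does not exit, part (i) gives $\mathit{hi}-\mathit{lo}>1/(4\eta^3)$ from then on. Every tested $a$ is therefore at least $1/(8\eta^3)$, and the loop exits after $O(\log(2\eta))$ passes. This gives the cost per iteration.

At most $2\Gamma/(\eps\eta)+1=2\Gamma\eta^2+1$ iterations have $a_t=\eta$. By (iii) each raises $\Phi$ by at most $1/(4\eta^2)$, so together they raise it by at most $\Gamma$. Every other iteration lowers $\Phi$ by at least $1/(2\eta^2)$. Since $\Phi$ starts at $\Gamma$ and is nonnegative by Fact~\ref{fact:gap}, there are at most $4\Gamma\eta^2$ of these. At termination $\Phi(S)\le2\Gamma$, and Fact~\ref{fact:gap} gives $\gap(\bar Z)\le\eps$.
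\end{proof}

\begin{remark}
We have described the method in exact arithmetic. Its primitives are matrix exponentials and their derivatives, square roots and linear systems, all on inputs of norm $\mathrm{poly}(md/\eps)$. They can be evaluated to inverse-polynomial accuracy in polylogarithmic depth \cite{JW,Cs}. Lemma~\ref{lem:newton} allows an inverse-polynomial error in every Newton step, and the tests in Algorithm~\ref{alg:fast} have slack. The parallel depth is therefore $\tilde O(\eps^{-2/3})$.
\end{remark}

Theorem~\ref{thm:newton} also applies to the matrix analogue of $\ell_\infty$ regression.

\begin{corollary}\label{cor:reg}
Given Hermitian $d\times d$ matrices $B,A_1,\dots,A_n$ with the $A_j$ linearly independent, one can minimize $\|B-\sum_jx_jA_j\|$ over $x\in\mathbb R^n$ to within a factor $1+\eps$ using $\tilde O(d^{1/3}\eps^{-2/3})$ linear systems.
\end{corollary}

\section{Semidefinite programming with first-order queries}
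We now consider an SDP game with unknown constraints $A=(A_1,\dots,A_m)$. Throughout this section the first block of every pair is diagonal. For any tuple $B$ of Hermitian matrices, let $F_B$ be the corresponding operator, so that $F=F_A$. We call $B$ \emph{consistent} if all $\|B_i\|\le1$ and $F_B$ agrees with every answer received so far. The consistent tuples form a closed convex set containing $A$. For a positive definite pair $W=(W^{(1)},W^{(2)})$, define the Euclidean norm
\[
\|D\|_W^2=\sum_{i=1}^mW^{(1)}_{ii}\,\tr(W^{(2)}D_i^2).
\]

As in Section~\ref{sec:acc}, we take steps of length $O(1/\eta)$, over which cubic terms are negligible. The model then needs to be accurate only in the norm $\|\cdot\|_C$, where $C$ is the current pair of states.

Fix a pair $\bar S$, let $C=\nabla\Phi(\bar S)$, and let $B$ be a model. For $a\ge0$, the equation
\[
Z=\nabla\Phi(\bar S-aF_B(Z))
\]
characterizes the saddle point of the model game, scaled by $a$ and regularized by $\KL(\cdot\|C)$. Its solution $Z(a)$ is unique and continuous in $a$, with $Z(0)=C$. Put $\theta=(16\eta)^{-2}$, where $\eta$ is chosen below. Let $\mathsf{Trial}(\bar S,B)$ return $(a,Z(a))$, taking $a=\eta$ if $\KL(Z(\eta)\|C)\le\theta$, and otherwise any $a<\eta$ with $\KL(Z(a)\|C)=\theta$. This requires no queries.

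\begin{lemma}\label{lem:accept}
Let $(a,Z)=\mathsf{Trial}(\bar S,B)$ and $h=\KL(Z\|C)$. Suppose that $\|B_i\|,\|B'_i\|\le1$ for all $i$, that $F_B(C)=F_{B'}(C)$, that $F_{B'}(Z)=F(Z)$, and that $\|B'-B\|_C\le1/(8\eta)$. Then $S^+=\bar S-aF(Z)$ satisfies
\[
\Phi(S^+)\le\Phi(\bar S)-h/2\qquad\text{and}\qquad\|\sqrt{\nabla\Phi(S^+)}-\sqrt C\|_F^2\le3h .
\]
\end{lemma}

If the last hypothesis fails, the model has improved in the norm $\|\cdot\|_C$. However, $C$ changes over time. To add up these improvements we need a single pair of small trace that dominates every $C$ we visit. A chaining argument in the style of Rademacher and Menshov provides it.

\begin{lemma}\label{lem:env}
Let $C_t$ be positive semidefinite for all integers $t$, with $C_t=C_0$ for $t\le0$. Define
\begin{equation}\label{eq:env}
W_t=(K+2)\Big(C_0+\sum_{k=0}^K2^{-k}\sum_{s=1}^t\big(\sqrt{C_s}-\sqrt{C_{s-2^k}}\big)^2\Big).
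\end{equation}
Then $W_t$ is nondecreasing in the semidefinite order, and $C_t\preceq W_t$ for $1\le t\le2^K$.
\end{lemma}

We keep the trace of $W_t$ small by starting each step from an average of the points $1,2,4,\dots,2^K$ rounds earlier. Let $K$ be the least positive integer with $2^K\ge514(K+1)^2\Gamma^2/\eps$, and set
\[
J=K+1=O(\log(\Gamma/\eps)),\qquad\eta=(\eps J^3\Gamma)^{-1/3},\qquad w_k=\frac{2^{-k}}{2-2^{-K}}\quad(0\le k\le K).
\]
The weights sum to one and satisfy $2^{-k-1}\le w_k\le2^{-k}$.

\begin{algorithm}[h]
\caption{$\mathsf{LearnedGame}$}\label{alg:learn}
\begin{algorithmic}
\STATE $B=0$. For $t\le0$, let $S_t=0$ and $C_t=\nabla\Phi(0)$.
\FOR{$t=1,2,\dots$, until $\sum_sa_s\ge J\Gamma/\eps$}
\STATE $\bar S_t=\sum_kw_kS_{t-2^k}$, \ $C_t=\nabla\Phi(\bar S_t)$, and $W_t$ as in \eqref{eq:env}.
\STATE Query $C_t$. Project $B$ onto the consistent set in the norm $\|\cdot\|_{W_t}$.
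\REPEAT
\STATE $(a,Z)=\mathsf{Trial}(\bar S_t,B)$. Query $Z$.
\STATE Project $B$ onto the consistent set in the norm $\|\cdot\|_{W_t}$. Let $D$ be the change in $B$.
\UNTIL{$\|D\|_{C_t}\le1/(8\eta)$}
\STATE $a_t=a$, \ $Z_t=Z$, \ $S_t=\bar S_t-a_tF(Z_t)$.
\ENDFOR
\RETURN $\bar Z=\sum_ta_tZ_t/\sum_ta_t$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:outer}
Let $h_t=\KL(Z_t\|C_t)$. After any number $T\ge1$ of completed rounds of Algorithm~\ref{alg:learn},
\[
\Big(\sum_{t\le T}a_t\Big)\gap(\bar Z)\le J\Gamma,\qquad\sum_{t\le T}h_t\le2J\Gamma,
\]
and each block of $W_T$ has trace at most $(J+1)(1+24J\Gamma)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
By Lemma~\ref{lem:outer}, the output is an $\eps$-equilibrium. Put $Q=J^2\Gamma^{4/3}\eps^{-2/3}$. As long as the method has not stopped, fewer than $J\Gamma/(\eta\eps)=Q$ completed rounds have $a_t=\eta$. Every other round has $h_t=\theta$, so there are at most $2J\Gamma/\theta\le512Q$ of them. Hence every round that is started has $t\le514Q\le2^K$, and $C_t\preceq W_t$ by Lemma~\ref{lem:env}.

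To count rejected trials, we track $\|A-B\|_{W_t}^2$. A projection that changes $B$ by $D$ lowers this quantity by at least $\|D\|_{W_t}^2\ge\|D\|_{C_t}^2$. For a rejected trial the decrease exceeds $1/(64\eta^2)$. In particular, every round ends.

The quantity rises only when $W_t$ changes. Let $\omega_t=\tr W_t^{(1)}\tr W_t^{(2)}$. Since $\|A_i-B_i\|\le2$ and $W_t^{(1)}\otimes W_t^{(2)}$ is nondecreasing, the initial value is at most $4\omega_1$ and the rise at round $t$ is at most $4(\omega_t-\omega_{t-1})$. The total number of rejections is thus at most
\[
256\eta^2\omega_T=O(\eta^2J^4\Gamma^2)=O(Q).
\]
Each round makes two queries besides its rejected trials, so the method makes $O(Q)$ queries in all.

For optimality we use the theorem of Kornowski and Shamir \cite{KS}. Consider classical zero-sum games with payoff matrix $P$ having entries in $[-1,1]$, accessed by queries $(x,y)\mapsto(Px,P^\top y)$. They show that a deterministic method needs $\tilde\Omega(\eps^{-2/3})$ queries to find an $\eps$-equilibrium, in sufficiently high dimension. Take $A_i$ to be the diagonal matrix holding the $i$th column of $P$. Then one such query simulates one first-order query, and the diagonals of an $\eps$-equilibrium form an $\eps$-equilibrium of $P$.
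\end{proof}

\section{First-order methods for quantum games}
The proof of Lemma~\ref{lem:accept} uses the fact that one player's states commute. When neither player's states do, the game can hide an arbitrary Euclidean least-squares problem.

\begin{lemma}\label{lem:embed}
Let $M\in\mathbb C^{n\times n}$ and $b\in\mathbb C^n$, with $\|M\|\le1$ and $\|b\|_2\le1$. There is an observable $U$ with $\|U\|\le1$ such that, for all $X,Y\in\cS_{n+1}$,
\[
\tr U(X\otimes Y)=\tfrac13\operatorname{Re}\ip{u(Y),Mu(X)-b}.
\]
The answer to a first-order query at $(X,Y)$ is determined by $b$, $Mu(X)$ and $M^\dagger u(Y)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=2k$. Given orthonormal families $e_1,\dots,e_k$ and $f_1,\dots,f_k$ in $\mathbb C^n$, set $f_{k+1}=0$ and
\[
M=\tfrac12\sum_{j=1}^k(f_j-f_{j+1})e_j^\dagger,\qquad b=\frac{f_1}{2\sqrt k}.
\]
Then $\|M\|\le1$, and the unit vector $\sum_je_j/\sqrt k$ solves $Mu=b$. So the game of Lemma~\ref{lem:embed} has value $0$.

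Suppose a method makes at most $k-1$ queries. Pad it to exactly $k-1$, and regard its output as a $k$th query. Write $u_s=u(X_s)$ and $v_s=u(Y_s)$ for the $s$th query $(X_s,Y_s)$. We fix $f_1$ in advance and choose the other vectors as the queries arrive. At query $s$, we choose $e_s$ orthogonal to $e_1,\dots,e_{s-1},u_1,\dots,u_s$. If $s<k$, we also choose $f_{s+1}$ orthogonal to $f_1,\dots,f_s,v_1,\dots,v_s$. The dimension $2k$ leaves room for this. The vectors $Mu_s$ and $M^\dagger v_s$ involve only $e_1,\dots,e_s$ and $f_1,\dots,f_{s+1}$, so every answer agrees with the final instance.

Since $u_k\perp e_k$, the unit vector $f=\sum_{j\le k}f_j/\sqrt k$ satisfies $\ip{f,Mu_k}=0$, whereas $\ip{f,b}=1/(2k)$. The gap of the output is therefore at least $\frac13\|Mu_k-b\|_2\ge1/(6k)>\eps$.
\end{proof}

\section{Conclusion}
Higher-order smoothness of softmax remains useful without commutativity, and it yields the rate $\eps^{-2/3}$ for every game between two sets of states. First-order queries suffice for this rate if one player is classical, and do not suffice if both are quantum. It remains open whether $\eps^{-2/3}$ is the best parallel depth achievable with polynomial work, and whether the rate can be reached with nearly linear work per iteration.

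\appendix
\section{Proofs}

\subsection{Proof of Fact~\ref{fact:est}}
Let $X$ and $X'$ have eigenvalues $\alpha_i$ and $\beta_j$, and let $c_{ij}$ be the squared overlaps of their eigenvectors. The matrix $(c_{ij})$ is doubly stochastic, so
\[
\KL(X\|X')=\sum_{i,j}c_{ij}\Big(\alpha_i\log\frac{\alpha_i}{\beta_j}-\alpha_i+\beta_j\Big)\ge\sum_{i,j}c_{ij}\big(\sqrt{\alpha_i}-\sqrt{\beta_j}\big)^2=\|\sqrt X-\sqrt{X'}\|_F^2 .
\]
For the second claim, the Golden--Thompson inequality and $e^E\preceq I+E+E^2$ give
\[
\smax(S+E)-\smax(S)\le\log\tr\rho e^E\le\ip{\rho,E}+\ip{\rho,E^2}.\qquad\qed
\]

\subsection{Proof of Lemma~\ref{lem:third}}
Adding multiples of $I$ to $S$ or $E$ changes neither derivative. We may thus assume $e^S=\rho$ and $\ip{\rho,E}=0$, at the cost of at most doubling $\|E\|$. The two derivatives then equal $z''(0)$ and $z'''(0)$, where $z(t)=\tr e^{S+tE}$. Put $p(s)=\|\rho^sE\rho^{1/2-s}\|_F^2$. By Duhamel's formula,
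\[
z''(0)=2\int_0^{1/2}p(s)\,ds,\qquad z'''(0)=2\iint\tr(E\rho^{s_1}E\rho^{s_2}E\rho^{s_3})\,ds_1\,ds_3,
\]
where the double integral is over $s_1+s_2+s_3=1$ with all $s_i\ge0$.

The integrand is invariant under cyclic shifts of $(s_1,s_2,s_3)$. We may therefore integrate over the region where $s_2$ is largest, and multiply by three. In that region $s_1,s_3\le1/2$, and
\[
\big|\tr\big(E\cdot\rho^{s_1}E\rho^{1/2-s_1}\cdot\rho^{1/2-s_3}E\rho^{s_3}\big)\big|\le\|E\|\,\frac{p(s_1)+p(s_3)}2 .
\]
Integrating this bound over $[0,1/2]^2$ gives $|z'''(0)|\le\frac32\|E\|z''(0)$. Restoring the factor two proves the first claim.

It follows that $g(t)=\smax(S+tE)$ satisfies $e^{-3\|E\|}g''(0)\le g''(t)\le e^{3\|E\|}g''(0)$ on $[0,1]$. Since $5/6\le e^{-3/20}$ and $e^{3/20}\le7/6$, Taylor's formula gives the second claim. \qed

\subsection{Proof of Lemma~\ref{lem:newton}}
Write $p_\lambda=\varphi+\lambda\psi$ and $\gamma_\lambda(x)=(p_\lambda(x)-p_\lambda(x_\lambda))/\lambda$. By strong convexity, $\nm{x-x_\lambda}^2\le2\gamma_\lambda(x)$. Let $\gamma_0=1/6400$ and $\xi=10^{-6}\delta^2$.

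\emph{One step.} Fix any weight $\lambda$ and a point $x$ with $\gamma_\lambda(x)\le\gamma_0$. Abbreviate $p=p_\lambda$, $\Omega=\Omega_{x,\lambda}$, $q=q_x$ and $g=\lambda\gamma_\lambda(x)$. Lemma~\ref{lem:third} gives
\begin{equation}\label{eq:close}
|p(y')-\Omega(y')|\le q(y')/6\qquad\text{whenever }\nm{y'-x}\le1/20 .
\end{equation}
Let $y$ minimize $\Omega$, and let $\nu=\Omega(x)-\Omega(y)$. Optimality of $y$ implies that, for all $y'\in\mathcal X$,
\begin{equation}\label{eq:growth}
\Omega(y')-\Omega(y)\ge\tfrac12\nabla^2\varphi(x)[y'-y,y'-y]+\tfrac\lambda2\nm{y'-y}^2 .
\end{equation}
In particular, $\nu\ge q(y)+\frac\lambda2\nm{y-x}^2$.

We first bound the length of the step. If $\tau\in[0,1]$ and $\tau\nm{y-x}\le1/40$, then convexity of $\Omega$ and \eqref{eq:close} give $p(x+\tau(y-x))\le p(x)-\frac56\tau\nu$. Hence $g\ge\frac56\tau\nu$. If $\nm{y-x}>1/40$, the largest permitted $\tau$ would give $g>\lambda/3840$, a contradiction. So $\nm{y-x}\le1/40$, and taking $\tau=1$ gives $q(y)\le\nu\le\frac65g\le\lambda$.

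Next we bound $\nu$ from below. Let $c=\Omega(x_\lambda)-\Omega(x)-q(x_\lambda)$. Since $\nm{x_\lambda-x}\le1/40$, inequality \eqref{eq:close} gives $c\le-g-\frac56q(x_\lambda)$. By convexity of $\psi$,
\[
\Omega(x+\tau(x_\lambda-x))-\Omega(x)\le\tau c+\tau^2q(x_\lambda).
\]
With $\tau=5/6$, this yields $\nu\ge\frac56g$.

Now let $x^+$ be a $\xi$-accurate step. By \eqref{eq:growth}, we have $\nm{x^+-y}\le1/40$ and $q(x^+)\le2\nu+2\lambda\xi$. Applying \eqref{eq:close} once more gives $p(x^+)\le p(x)-\frac23\nu+\frac43\lambda\xi$. Therefore
\begin{equation}\label{eq:halve}
\gamma_\lambda(x^+)\le\gamma_\lambda(x)/2+2\xi\le0.52\,\gamma_0 .
\end{equation}

\emph{The sequence of weights.} Let $\lambda$ again denote the target weight, and start with $\lambda'=\max\{\lambda,120\}$. Since $\varphi$ is $2$-Lipschitz, $\gamma_{\lambda'}(x_0)\le2/\lambda'^2\le\gamma_0$. After each step, replace $\lambda'$ by
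\[
\lambda''=\max\{\lambda,\ \lambda'/(1+\gamma_0/4)\}.
\]
Comparing the optimality of two minimizers shows that $\psi(x_\lambda)$ is nonincreasing in $\lambda$, so $\psi(x_{\lambda''})\le1$. We also have
\[
\lambda''\gamma_{\lambda''}(x)=p_{\lambda'}(x)-p_{\lambda'}(x_{\lambda''})+(\lambda'-\lambda'')\big(\psi(x_{\lambda''})-\psi(x)\big).
\]
Hence $\gamma_{\lambda''}(x)\le(1+\gamma_0/4)\gamma_{\lambda'}(x)+\gamma_0/4$. Together with \eqref{eq:halve}, this shows that every step starts with $\gamma\le\gamma_0$. The weight reaches $\lambda$ after $O(\log(2+1/\lambda))$ steps. A further $O(\log(2/\delta))$ steps give $\gamma_\lambda\le\delta^2/2$. \qed

\subsection{Proof of Lemma~\ref{lem:solve}}
Apply Lemma~\ref{lem:newton} on $\cS_m$ with
\[
\nm X=\eta\|X\|_1,\qquad\varphi(X)=\smax(S_2+\eta\cA X),\qquad\psi=\eta^2\KL(\cdot\|X_0),\qquad\lambda=\frac1{a\eta},\qquad\delta=\frac1{64\eta^7}.
\]
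Then $x_\lambda=X_a$, and the hypothesis $\psi(x_\lambda)\le1$ is exactly $h(a)\le\eta^{-2}$. There are $O(\log(2\eta))$ Newton steps, with weights $\lambda'\in[\eta^{-2},120\eta^2]$. It remains to implement one such step, from a state $X_c$, to accuracy $\xi=10^{-6}\delta^2$.

Let $\kappa=\lambda'\eta^2\ge1$ and $G=\nabla\varphi(X_c)$. Let $N=\eta H^{1/2}\cA$, where $H$ is the Hessian operator of $\smax$ at $S_2+\eta\cA X_c$. By \eqref{eq:hess}, we have $\|NX\|_F\le\eta\|X\|_1$, and hence $\|N^*v\|\le\eta\|v\|_F$. Up to a constant, the model is
\[
\ip{G,X}+\tfrac12\|N(X-X_c)\|_F^2+\kappa\KL(X\|X_0).
\]
For a Hermitian $d\times d$ matrix $v$, replace the quadratic term by its lower bound $\ip{v,N(X-X_c)}-\frac12\|v\|_F^2$. By \eqref{eq:gibbs}, the resulting function is minimized at
\[
X(v)=\nabla\smax\big(S_1-(G+N^*v)/\kappa\big).
\]
So $X(v)$ minimizes the model up to the slack in that bound, which is $\frac12\|N(X(v)-X_c)-v\|_F^2$. The vector inside this norm is $-\kappa$ times the gradient of
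\[
\pi(v)=\smax\big(S_1-(G+N^*v)/\kappa\big)+\frac{\ip{v,NX_c}}\kappa+\frac{\|v\|_F^2}{2\kappa}.
\]
Thus the minimizer $v^*$ of $\pi$ satisfies $v^*=N(X(v^*)-X_c)$, and $X(v^*)$ is the exact minimizer of the model. The last claim of Lemma~\ref{lem:newton} now gives $\frac12\|v^*\|_F^2\le\lambda'$.

We apply Lemma~\ref{lem:newton} a second time, to $\pi$ on the whole space. Use the norm $\nm v=(\eta/\kappa)\|v\|_F$, the regularizer $\psi(v)=\frac12\nm v^2$ and the target weight $\kappa/\eta^2=\lambda'$. The conditions on $M$ and $\ell$ follow from the bounds on $N$, and
\[
\psi(v^*)\le\eta^2\lambda'/\kappa^2=1/\kappa\le1 .
\]
Each Newton step is now one positive definite linear system in $d^2$ unknowns. Finally,
\[
\|N(X(v)-X_c)-v\|_F\le\eta\|X(v)-X(v^*)\|_1+\|v-v^*\|_F\le\eta(1+\lambda')\nm{v-v^*}.
\]
So an accuracy $\nm{v-v^*}\le1/\mathrm{poly}(2\eta)$ makes the slack at most $\lambda'\xi$, and this takes $O(\log(2\eta))$ systems.

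All step counts are fixed in advance, and each $X(v)$ is a state. The procedure therefore has the stated cost and returns a state even if $h(a)>\eta^{-2}$. \qed

\subsection{Proof of Lemma~\ref{lem:step}}
Let $\varphi(X)=\smax(S_2+\eta\cA X)$. Both $\varphi$ and $Y(\cdot)$ are $\eta$-Lipschitz in the trace norm.

(i) Adding the strong convexity inequalities at $X_a$ and at $X_b$ gives
\[
\|X_a-X_b\|_1^2\le\frac{|a-b|}\eta\,|\varphi(X_a)-\varphi(X_b)|,
\]
so $\|X_a-X_b\|_1\le|a-b|$. Optimality of $X_a$ then gives $h(a)-h(b)\le\frac a\eta(\varphi(X_b)-\varphi(X_a))\le\eta|a-b|$. The reverse bound is symmetric.

(ii) The map $X\mapsto X'=\nabla\smax(S_1-a\cA^*Y(X))$ is $\eta^2$-Lipschitz, and it fixes $X_a$ by the optimality condition of \eqref{eq:prox}. Hence $r_a(X)\le2\eta^2\|X-X_a\|_1$.

(iii) First consider $X_a$, and write $Y=Y(X_a)$. By \eqref{eq:gibbs},
\[
\smax(S_1-a\cA^*Y)-\smax(S_1)=-a\ip{Y,\cA X_a}-h(a).
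\]
Using convexity twice, and $a\le\eta$,
\[
\smax(S_2+a\cA X_a)-\smax(S_2)\le\frac a\eta\big(\varphi(X_a)-\smax(S_2)\big)\le a\ip{Y,\cA X_a}.
\]
Adding the two lines gives $\Xi_a(X_a)\le-h(a)$.

For general $X$, the state $X'$ minimizes the objective of \eqref{eq:prox} plus the linear term $\ip{a\cA^*(Y(X)-Y(X')),\cdot}$. The coefficient of this term has operator norm at most $\eta^2r_a(X)$. Strong convexity gives $\|X'-X_a\|_1\le\eta^2r_a(X)$, and so $\|X-X_a\|_1\le2\eta^2r_a(X)\le1/(8\eta^4)$. Since $\Xi_a$ is $2\eta^2$-Lipschitz, the claim follows. \qed

\subsection{Proof of Corollary~\ref{cor:reg}}
After a least-squares computation, we may assume that the $A_j$ are orthonormal and orthogonal to $B$ in the Frobenius inner product, and that $B\neq0$. Let $x^*$ be optimal, with value $\mathrm{OPT}$. Then
\[
\|B\|_F^2+\|x^*\|_2^2\le d\cdot\mathrm{OPT}^2\qquad\text{and}\qquad\mathrm{OPT}\le\|B\|_F .
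\]
So one of the values $\tau=2^i\|B\|_F$, with $0\le i\le\lceil\log_2\sqrt d\rceil$, lies between $\sqrt d\,\mathrm{OPT}$ and $2\sqrt d\,\mathrm{OPT}$. We try them all and keep the best result. For Hermitian $X$ of order $n+1$, define
\[
L(X)=B\tr X-\tau\sum_j\operatorname{Re}u_j(X)\,A_j,\qquad\cA X=\frac1{2\tau}\diag(L(X),-L(X)).
\]
Then $\|\cA X\|\le\|X\|_1$. For the correct $\tau$, the game has value $\mathrm{OPT}/(2\tau)$. Theorem~\ref{thm:newton} with accuracy $\eps/(4\sqrt d)$ yields $x=\tau\operatorname{Re}u(X)$ of value at most $(1+\eps)\mathrm{OPT}$. \qed

\subsection{Proof of Lemma~\ref{lem:accept}}
Let $D=B'-B$, so that $\|D_i\|\le2$ and $F_D(C)=0$. Put
\[
\tilde S=\bar S-aF_B(Z),\qquad E=S^+-\tilde S=-aF_D(Z)=-aF_D(Z-C).
\]
Then $Z=\nabla\Phi(\tilde S)$, and $Z$ is orthogonal to both $\tilde S-\bar S$ and $E$. Applying \eqref{eq:breg} twice gives
\begin{equation}\label{eq:acc}
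\Phi(S^+)=\Phi(\bar S)-h+\KL(Z\|\nabla\Phi(S^+)).
\end{equation}

Let $\Delta=\sqrt Z-\sqrt C$, with blocks $\Delta_1$ and $\Delta_2$, and let $r=\|\Delta\|_F$. By Fact~\ref{fact:est}, $r\le\sqrt h\le1/(16\eta)$. From $Z-C=\sqrt Z\Delta+\Delta\sqrt C$ we see that each block of $Z-C$ has trace norm at most $2r$. Hence $\|E\|\le4\eta r\le1$.

To bound $\|E\sqrt C\|_F$, we expand
\[
Z-C=\sqrt C\Delta+\Delta\sqrt C+\Delta^2 .
\]
Let $c_i$ and $\delta_i$ be the diagonal entries of $C^{(1)}$ and $\Delta_1$. Let $\beta_i=\|D_i\sqrt{C^{(2)}}\|_F$, so that $\sum_ic_i\beta_i^2=\|D\|_C^2$. The second block of $E$ is $E_2=a\sum_i(2\sqrt{c_i}\,\delta_i+\delta_i^2)D_i$. By the Cauchy--Schwarz inequality,
\[
\|E_2\sqrt{C^{(2)}}\|_F\le2\eta\|\Delta_1\|_F\big(\|D\|_C+\|\Delta_1\|_F\big).
\]
The first block $E_1$ is diagonal, and its $i$th entry is at most $\eta(2\beta_i\|\Delta_2\|_F+2\|\Delta_2\|_F^2)$ in absolute value. By Minkowski's inequality with weights $c_i$,
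\[
\|E_1\sqrt{C^{(1)}}\|_F\le2\eta\|\Delta_2\|_F\big(\|D\|_C+\|\Delta_2\|_F\big).
\]
Combining the two blocks,
\[
\|E\sqrt Z\|_F\le\|E\sqrt C\|_F+\|E\|r\le2\eta r\|D\|_C+6\eta r^2\le\tfrac58r .
\]
Now \eqref{eq:breg} and Fact~\ref{fact:est} give $\KL(Z\|\nabla\Phi(S^+))\le\frac{25}{64}r^2\le h/2$. With \eqref{eq:acc}, this proves the first claim. The second follows from Fact~\ref{fact:est} and the triangle inequality through $\sqrt Z$, because $(1+1/\sqrt2)^2\le3$. \qed

\subsection{Proof of Lemma~\ref{lem:env}}
Monotonicity is immediate. Fix $t\le2^K$. Put $\Delta_{k,s}=\sqrt{C_s}-\sqrt{C_{s-2^k}}$, which vanishes for $s\le0$, and define
\[
M_k=2^{-k}\sum_{j=0}^{2^k-1}\sqrt{C_{t-j}},\qquad P_k=2^{-k}\sum_{j=0}^{2^k-1}\Delta_{k,t-j}.
\]
Then $M_0=\sqrt{C_t}$ and $M_k-M_{k+1}=P_k/2$. Since $t\le2^K$, we also have $M_K=\sqrt{C_0}+P_K$. Hence
\[
\sqrt{C_t}=\sqrt{C_0}+P_K+\tfrac12\sum_{k<K}P_k .
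\]
The square is operator convex, so $C_t\preceq(K+2)(C_0+\sum_{k\le K}P_k^2)$. For the same reason, $P_k^2\preceq2^{-k}\sum_{s=1}^t\Delta_{k,s}^2$. \qed

\subsection{Proof of Lemma~\ref{lem:outer}}
If a sequence satisfies $f_t=f_0$ for all $t\le0$, then
\begin{equation}\label{eq:tele}
\sum_{t=1}^T\Big(f_t-\sum_kw_kf_{t-2^k}\Big)=\sum_kw_k\Big(\sum_{t=T-2^k+1}^Tf_t-2^kf_0\Big).
\end{equation}
Let $V_t=\nabla\Phi(S_t)$. By \eqref{eq:breg},
\[
g_t:=\sum_kw_k\Phi(S_{t-2^k})-\Phi(\bar S_t)=\sum_kw_k\KL(C_t\|V_{t-2^k})\ge0 .
\]
The accepted trial of round $t$ satisfies the hypotheses of Lemma~\ref{lem:accept}, with $B$ and $B'$ the models before and after its projection. Therefore
\[
\Phi(S_t)-\sum_kw_k\Phi(S_{t-2^k})\le-g_t-h_t/2 .
\]
Apply \eqref{eq:tele} first to $f_t=S_t$ and then to $f_t=\Phi(S_t)$. Using Fact~\ref{fact:gap} and $\sum_kw_k2^k\le J$, we obtain
\[
0\le\Big(\sum_{t\le T}a_t\Big)\gap(\bar Z)\le\sum_kw_k\sum_{t=T-2^k+1}^T\Phi(S_t)\le J\Gamma-\sum_{t\le T}\Big(g_t+\frac{h_t}2\Big).
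\]
This proves the first two claims.

For the last claim, set $h_s=0$ for $s\le0$, where $V_s=C_s$. The triangle inequality through $\sqrt{V_{t-2^k}}$, Fact~\ref{fact:est} and Lemma~\ref{lem:accept} give
\[
\|\sqrt{C_t}-\sqrt{C_{t-2^k}}\|_F^2\le2\KL(C_t\|V_{t-2^k})+6h_{t-2^k}.
\]
Multiply by $2^{-k}\le2w_k$ and sum over $k$ and $t\le T$. The total is at most $4\sum_tg_t+12\sum_th_t\le24J\Gamma$. Taking traces in \eqref{eq:env} completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:embed}}
Let $V=\sum_{i,j=1}^nM_{ij}\,|0\rangle\langle j|\otimes|i\rangle\langle0|$. It maps the span of the vectors $|j,0\rangle$ into the span of the vectors $|0,i\rangle$, acting as $M$, and it vanishes on the orthogonal complement of the first span. The two spans are orthogonal, so $\|V+V^\dagger\|=\|M\|$. Define
\[
U=\tfrac13\Big(2(V+V^\dagger)-I\otimes\big(|b\rangle\langle0|+|0\rangle\langle b|\big)\Big).
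\]
Then $\|U\|\le1$. Moreover,
\[
\tr V(X\otimes Y)=\sum_{i,j}M_{ij}X_{j0}Y_{0i}=\tfrac14\ip{u(Y),Mu(X)},\qquad\tr Y|b\rangle\langle0|=\tfrac12\ip{u(Y),b},
\]
which gives the stated payoff. As a linear function of $Y$, the payoff is determined by $Mu(X)-b$. As a linear function of $X$, it is determined by $M^\dagger u(Y)$ and $\ip{u(Y),b}$. \qed

\end{document}
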